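\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Drift of random walks on torsion groups:\\ nearly diffusive and prescribed rates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Erschler asked how small the drift of a random walk on an infinite torsion group can be. We show that on suitable torsion Grigorchuk groups the drift of every simple random walk is at most $\sqrt{n\ln n}$ times an arbitrarily slowly growing factor, and that the order $\sqrt{n\ln n}$ cannot be lowered within this family. With the same precision, every regular sublinear function above $\sqrt{n\ln n}\,\ln\ln n$ is the drift of a torsion group of intermediate growth. In particular, the drift exponents of infinite torsion groups fill the interval $[1/2,1]$.
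\end{abstract}

\section{Main Results}
Let $G$ be an infinite finitely generated group with a word length $|\cdot|$. We call a probability measure $\mu$ on $G$ \emph{admissible} if it is symmetric and its support is finite and generates $G$. Let $X_n=g_n\cdots g_1$, where the $g_i$ are independent with law $\mu$, and let $L(n):=\E|X_n|$ be the \emph{drift}. Lee and Peres \cite{LP} proved that $L(n)$ is always at least of the diffusive order $\sqrt n$. Examples with $L(n)$ of order $n^\theta$ were given by Erschler \cite{E04} for $\theta=1-2^{-k}$ and by Amir and Vir\'ag \cite{AV} for $3/4\le\theta<1$. Brieussel and Zheng \cite{BZ} realized every regular function between $\sqrt n$ and $n$, up to a constant factor, as the drift of a particular walk. Their groups have exponential growth and map onto $\Z$.

Less is known for torsion groups. Erschler \cite[Conjecture 1.7]{E19} conjectured that they are never diffusive, and asked in the same place for a description of their smallest possible drifts. The basic examples are the groups $G_\omega$ of Grigorchuk \cite{G84}, indexed by sequences $\omega$ over three symbols. They are torsion groups of intermediate growth when $\omega$ belongs to the set $\Omega$ of sequences containing each symbol infinitely often. The first Grigorchuk group is not diffusive \cite{E05}, and the known bounds on its drift are about $n^{0.65}$ and $n^{3/4}$ (see \cite[Section 6]{Gou}). The exponent $3/4$ comes from entropy estimates \cite{BE17,Bri}. Erschler \cite{E19} observed that the drift of some $G_\omega$ is close to $\sqrt n$ along a subsequence of times. However, we know of no earlier example of an infinite torsion group, or of a group of intermediate growth, with $L(n)=O(n^\theta)$ for some $\theta<3/4$.

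Here we find the smallest drift in Grigorchuk's family up to an arbitrarily slowly growing factor, and we realize the regular rates above it. In the following theorems $\eta$ is any positive non-decreasing function with $\eta(n)\to\infty$.

\begin{theorem}\label{th:upper}
There is $\omega\in\Omega$ such that, for every admissible measure on the infinite torsion group $G_\omega$, almost surely
\begin{equation}\label{eq:upper}
|X_n|\le\eta(n)\sqrt{n\ln n}\qquad\text{for all large }n.
\end{equation}
The same bound holds for $L(n)$.
\end{theorem}

\begin{theorem}\label{th:sharp}
For every $\omega\in\Omega$, the uniform measure on the four standard generators of $G_\omega$ satisfies
\begin{equation}\label{eq:sharp}
\limsup_{n\to\infty}\frac{L(n)}{\sqrt{n\ln n}}>0.
\end{equation}
\end{theorem}

\begin{theorem}\label{th:real}
Let $f$ be a positive function on a half-line $[x_0,\infty)$ such that $f(x)$ and $x/f(x)$ are non-decreasing, $x/f(x)\to\infty$, and
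\begin{equation}\label{eq:f}
f(x)\ge\sqrt{x\ln x}\,\ln\ln x .
\end{equation}
There is a finitely generated torsion group $\Delta$ of intermediate growth with the following property. For every admissible measure on $\Delta$ there is $\delta>0$ such that almost surely
\begin{equation}\label{eq:real}
\delta f(n)\le|X_n|\le\eta(n)f(n)\qquad\text{for all large }n.
\end{equation}
The same bounds hold for $L(n)$.
\end{theorem}

We refer to \eqref{eq:upper}, \eqref{eq:sharp} and \eqref{eq:real} as the \emph{upper bound}, the \emph{sharpness} and the \emph{realization}. Taking $f(x)=\sqrt x\ln x$, $f(x)=x^\theta$ and $f(x)=x/\ln x$, and using \cite{LP}, we see that the values of $\lim\ln L(n)/\ln n$ on infinite torsion groups form exactly the interval $[1/2,1]$. The same is true for groups of intermediate growth. In our examples this exponent does not depend on the admissible measure.

Theorem \ref{th:upper} answers Erschler's question for torsion groups up to the factor $\eta(n)\sqrt{\ln n}$. We do not decide whether a torsion group outside Grigorchuk's family can have drift $o(\sqrt{n\ln n})$. In particular we do not settle her conjecture, nor the related question in Erschler and Zheng \cite{EZ} of whether a group of intermediate growth can be diffusive.

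The word metrics of a group are equivalent, so we use a convenient one in each case. The letters $C$ and $\delta$ denote positive constants, which may depend on the group and on $\mu$ and may change between occurrences. Constants with a subscript are fixed. Let $j(k)$ be the number of maximal constant blocks in $\omega_0\omega_1\cdots\omega_k$, and put
\[
\kappa(k):=120^{\,j(k)}.
\]
For Theorems \ref{th:upper} and \ref{th:real} we take any $\omega\in\Omega$ whose blocks are so long that
\begin{equation}\label{eq:omega}
\kappa(n)^4\le\min\{\eta(n),n\}\qquad\text{for all large }n.
\end{equation}

Section \ref{sec:prelim} describes the groups and contains a martingale estimate for their action. Sections \ref{sec:upper}, \ref{sec:sharp} and \ref{sec:real} treat the upper bound, the sharpness and the realization, in this order.

\section{Preliminaries on Grigorchuk Groups}\label{sec:prelim}
Let $V=\{1,b,c,d\}$ be the Klein four-group. We identify the three symbols with the non-zero homomorphisms $V\to\Z/2\Z$. Write $\nu(x)$ for the $2$-adic valuation of $x\in\Z$. The group $G_\omega$ is generated by the following permutations of $\Z$:
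\[
a(x)=1-x,\qquad v(0)=0,\qquad v(x)=(-1)^{\omega_{\nu(x)}(v)}x\quad(v\in V,\ x\ne0).
\]
Apart from loops and multiple edges, the graph of this action is the ray $0,1,-1,2,-2,\dots$. Put $\iota_0(y)=2y$ and $\iota_1(y)=1-2y$. Direct substitution gives
\begin{equation}\label{eq:rec}
a\iota_0=\iota_1,\qquad a\iota_1=\iota_0,\qquad v\iota_0=\iota_0v,\qquad v\iota_1=\iota_1a^{\omega_0(v)},
\end{equation}
where the generators on the right-hand sides belong to the shifted sequence $\omega_1\omega_2\cdots$. Thus $G_\omega$ acts faithfully on the binary tree of residue classes modulo $2^k$, $k\ge0$, and \eqref{eq:rec} is the usual recursive definition from \cite{G84}. We always assume $\omega\in\Omega$.

We also need the permutational wreath products of Bartholdi and Erschler \cite{BE12}. Let $K$ be a finite abelian group, $E:=V\times K$ and $S:=\{a\}\cup E$. Let $W_\omega$ be the permutation group of $\Z\times K$ generated by $S$, where $a(x,\gamma)=(1-x,\gamma)$ and $e=(v,\gamma')\in E$ acts by
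\[
e(0,\gamma)=(0,\gamma'\gamma),\qquad e(x,\gamma)=(v(x),\gamma)\quad(x\ne0).
\]
Word length refers to $S$. For trivial $K$ we recover $G_\omega$. The relations \eqref{eq:rec} remain valid with $e$ in place of $v$, if we put $\omega_0(e):=\omega_0(v)$.

For $g\in W_\omega$ and $i\in\{0,1\}$ we can write $g\iota_i=\iota_{i'}g'$. The element $g'$ of the shifted group is the \emph{section} of $g$ at the class $i$. By iteration, $g$ has a section of level $\ell$ at each class modulo $2^\ell$. An element is determined by these sections and by its permutation of the classes. We read words from right to left. The section of a word is the word obtained by applying \eqref{eq:rec} to one letter at a time.

Let $m=2^k$, and let $\|x\|$ be the distance from $x$ to $2m\Z$. Each letter changes $\|x\|$ by at most one. Given a word $w$ and $x\in\Z/2m\Z$, follow the trajectory of $x$ as $w$ is read. A \emph{crossing} is a passage from one of the residues $0,m$ to the other. Define
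\[
N_k(w):=\max_{x\in\Z/2m\Z}\ (\text{number of successive crossings made by }x).
\]

Consider a group generated by $S$ and acting on $\Z$ as above, with an admissible measure $\mu$. For each element of the support of $\mu$ fix a word representing it, of length at most $R$, say. Concatenation gives a word $w_n$ representing $X_n$.

\begin{lemma}\label{lem:cross}
With probability at least $1-Cn^{-4}$,
\begin{equation}\label{eq:cross}
2^kN_k(w_n)\le C\left(\frac n{2^k}+\sqrt{n\ln n}\right)\qquad\text{for all }k\ge0.
\end{equation}
\end{lemma}

\begin{proof}
Let $m=2^k$. If $m<8R$, the bound follows from $N_k(w_n)\le Rn$. If $m>Rn$, then $N_k(w_n)=0$. Assume $8R\le m\le Rn$.

The chain $X_tx$ on $\Z/2m\Z$ is irreducible and has a symmetric kernel $p(x,y)$, which we regard as a system of conductances. Put
\[
Z_0:=\{x:\|x\|\le R\},\qquad Z_1:=\{x:\|x\|\ge m-R\}.
\]
If the trajectory of $x$ visits $0$ or $m$ during a step of the walk, then that step begins in $Z_0$ or $Z_1$, respectively. So it suffices to count the passages of the chain between $Z_0$ and $Z_1$.

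Let $h$ be the voltage of the unit current from $Z_1$ to $Z_0$. Thus $h=0$ on $Z_0$, $h$ equals the effective resistance $\rho$ on $Z_1$, and $h$ is harmonic elsewhere. We use two standard facts \cite[Chapter 2]{LyP}. First, the unit current is at most one on each edge. Hence $|h(x)-h(y)|\le C_1$ whenever $p(x,y)>0$, where $1/C_1$ is the least positive value of $\mu$. Second, $\rho$ is at least the sum of the reciprocal conductances of any disjoint cutsets. For $1\le i\le m/R-2$ the edges leaving $\{\|x\|\le iR\}$ form such cutsets, each of conductance at most $2R$. Hence $\rho\ge m/(4R^2)$.

We average the two exponential supermartingales with parameters $\pm\lambda$, where
\[
\lambda:=\frac2\rho+\sqrt{\frac{\ln n}{n}}.
\]
For $x\notin Z_1$ we have
\[
\sum_yp(x,y)\cosh(\lambda h(y))\le e^{C_1^2\lambda^2/2}\cosh(\lambda h(x)).
\]
This follows from Hoeffding's lemma if $x\notin Z_0$, and from $\cosh u\le e^{u^2/2}$ if $x\in Z_0$. By optional stopping, the hitting time $T$ of $Z_1$ from any point of $Z_0$ satisfies
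\[
\E\, e^{-C_1^2\lambda^2T/2}\le\frac1{\cosh(\lambda\rho)}\le e^{-\lambda\rho/2},
\]
because $\lambda\rho\ge2$. The function $\rho-h$ gives the same bound in the opposite direction. By the strong Markov property, the probability of $N$ passages by time $n$ is at most $\exp(C_1^2\lambda^2n/2-N\lambda\rho/2)$. For $N\ge(C_1^2+10)\lambda n/\rho$ this is at most $e^{-5\lambda^2n}\le n^{-5}$. There are at most $4Rn$ pairs $(k,x)$ to consider, and $m\lambda n/\rho\le C(n/m+\sqrt{n\ln n})$.
\end{proof}

Let $r_n$ be the least power of two exceeding $C_2\sqrt{n\ln n}$. If $C_2$ is large enough, then \eqref{eq:cross} implies
\begin{equation}\label{eq:nocross}
N_k(w_n)=0\qquad\text{for }2^k=r_n.
\end{equation}

\section{Upper Bound}\label{sec:upper}
The upper bound rests on the following deterministic statement, which holds for every $\omega\in\Omega$ and every $K$.

\begin{proposition}\label{prop:short}
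If $N_k(w)=0$, then the element of $W_\omega$ represented by $w$ has length at most $\kappa(k)2^k$.
\end{proposition}

For the induction we weaken the hypothesis. Call a word \emph{$k$-short} if no subword that begins and ends with a letter of $E$ maps one of the residues $0,2^k$ modulo $2^{k+1}$ to the other. A word with $N_k(w)=0$ is $k$-short. We need three lemmas.

\begin{lemma}\label{lem:section}
For $k\ge1$, both sections of a $k$-short word are $(k-1)$-short.
\end{lemma}

\begin{proof}
By \eqref{eq:rec}, a letter of $E$ in a section of $w$ comes from a letter of $E$ in $w$ applied to the even class. So a subword $u'$ of the section that begins and ends in $E$ comes from a subword $u$ of $w$ of the same kind, with $u\iota_0=\iota_0u'$. If $u'$ took one of $0,2^{k-1}$ to the other modulo $2^k$, then $u$ would take one of $0,2^k$ to the other modulo $2^{k+1}$.
\end{proof}

In the next two lemmas we name the elements of $V$ so that $\omega_0(d)=0$, and we put
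\[
E_0:=\langle d\rangle\times K,\qquad\tau:=ab.
\]
Then $E=\langle b\rangle\times E_0$. Since $b$ commutes with $E_0$, each conjugate of $E_0$ by an element of $\langle a,b\rangle$ has the form $\tau^iE_0\tau^{-i}$.

\begin{lemma}\label{lem:inside}
If $\omega_0=\dots=\omega_k$, then a $k$-short word represents an element of length at most $16\cdot2^k$.
\end{lemma}

\begin{proof}
Let $m=2^k$. Modulo $2m$ we have $b(x)\equiv-x$ and $\tau(x)\equiv x+1$, and $E_0$ is supported on $2m\Z\times K$. Hence $\tau^iE_0\tau^{-i}$ is supported on $(i+2m\Z)\times K$.

We may assume that $w$ contains a letter of $E$. Write the $t$-th such letter as $e_t$ or $be_t$, with $e_t\in E_0$. Let $\pi_t$ be the product of the $a$'s and $b$'s read before it, and let $\pi$ be the product of all of them. We compute these products in the infinite dihedral group acting on $\Z$ by $x\mapsto1-x$ and $x\mapsto-x$, and we put $i_t:=\pi_t^{-1}(0)$. Then $\pi_t\in\langle b\rangle\tau^{-i_t}$, so in $W_\omega$
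\[
w=\pi\prod_t\tau^{i_t}e_t\tau^{-i_t},
\]
with the factors ordered from right to left.

We have $|i_1|\le1$ and $|i_{t+1}-i_t|\le1$. The subword from the $t$-th to the $t'$-th letter of $E$ maps the residue $0$ to $\pm(i_t-i_{t'})$. As $w$ is $k$-short, $|i_t-i_{t'}|$ never equals $m$, and so it is always less than $m$. Factors with different values of $i_t$ therefore have disjoint supports and commute. Also $|i_t|\le m$. Collecting the factors with equal $i_t$, we obtain
\[
w=\pi\,\tau^{-m}e'_{-m}\,\tau e'_{-m+1}\cdots\tau e'_m\,\tau^{-m},\qquad e'_i\in E_0.
\]
Finally $|\pi^{-1}(0)|\le m+1$, so $\pi$ has length at most $2m+3$. The total length is at most $12m+4$.
\end{proof}

The third lemma rebuilds an element from its sections. Estimates of this kind go back to Grigorchuk \cite{G84}. The point here is to write all the sections simultaneously, so that a whole constant block of $\omega$ costs only one constant factor.

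\begin{lemma}\label{lem:across}
Suppose $\omega_0=\dots=\omega_{\ell-1}\ne\omega_\ell$, and let $t\ge1$ be an integer. If all sections of level $\ell$ of $g\in W_\omega$ have length at most $t$, then $|g|\le120\cdot2^\ell t$.
\end{lemma}

\begin{proof}
Let $m=2^\ell$, and choose the name $b$ so that $\omega_\ell(b)=0$. Let $W'$ be the group of the sequence $\omega_\ell\omega_{\ell+1}\cdots$. In $W'$, let $D':=\langle a,b\rangle$ and let $H'$ be the normal closure of $E_0$.

In $W'$ the sections of $b$ are $(b,1)$, so those of $(ab)^2$ are $(b,b)$. Hence $D'$ is dihedral of order $8$, with centre generated by $(ab)^2$, and its elements have length at most $4$. The group $H'$ is generated by the four subgroups $\tau^qE_0\tau^{-q}$, $0\le q<4$. We claim that
\begin{equation}\label{eq:split}
H'\cap D'=\{1\}.
\end{equation}
Elements of $H'$ preserve both classes modulo $2$, and their sections lie in the normal closure of $\{a\}\cup E_0$ in the next shifted group. Choose $k\ge0$ with $\omega_{\ell+1+k}=\omega_0$, and let that group act on $\Z/2^{k+2}\Z$. There $a$ is a product of $2^{k+1}$ transpositions, and there are $2^{k-i}$ pairs $\{x,-x\}$ of valuation $i\le k$. So $a$ is even and $e\in E$ has sign $(-1)^{\omega_0(e)}$. The normal closure in question consists of even permutations, while $b$ is odd. Thus $(ab)^2\notin H'$. Every non-trivial normal subgroup of $D'$ contains its centre, and \eqref{eq:split} follows.

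Consequently an element of $H'$ of length $t'$ is a product of at most $t'$ elements of the four subgroups above. Indeed, when we move all the $a$'s and $b$'s of a word for it to the left, their product lies in $H'\cap D'$.

We return to $W_\omega$ and put $D:=\langle a,b\rangle$. All sections of level $\ell$ of elements of $D$ lie in $D'$. The element $\tau$ acts as $x\mapsto x+1$ modulo $m$, and \eqref{eq:rec} gives $\tau^2\iota_0=\iota_0\tau$ at each of the first $\ell$ levels. Hence $\tau^m$ preserves all classes modulo $m$, its section at $m\Z$ is $\tau$, and $\tau^{4m}=1$. In particular, elements of $D$ have length at most $8m$.

Let $H$ be generated by the subgroups $\tau^{qm}E_0\tau^{-qm}$, $0\le q<4$. It is supported on $m\Z\times K$. Taking the section at $m\Z$ is an isomorphism $H\to H'$ which matches the two families of four subgroups. The groups $\tau^iH\tau^{-i}$, $0\le i<m$, have disjoint supports, and together they contain all $D$-conjugates of $E_0$. Therefore
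\[
g=\pi\prod_{i=0}^{m-1}\tau^iu_i\tau^{-i},\qquad\pi\in D,\quad u_i\in H.
\]
On $m\Z\times K$ the element $u_i$ agrees with $\tau^{-i}\pi^{-1}g\tau^i$. Its section thus lies in $D'g'D'$ for a section $g'$ of $g$, and has length at most $t+8$. It follows that $u_i=u_{i,1}\cdots u_{i,t+8}$, where each factor lies in one of the four subgroups generating $H$. For each $p$ we have, with suitable $e_q\in E_0$,
\[
\prod_{i=0}^{m-1}\tau^iu_{i,p}\tau^{-i}=\prod_{q=0}^{4m-1}\tau^qe_q\tau^{-q}=e_0\tau\,e_1\tau\cdots e_{4m-1}\tau .
\]
This has length at most $12m$. Hence $|g|\le8m+12m(t+8)\le120mt$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:short}]
We prove the bound for all $k$-short words by induction on $j(k)$. The case $j(k)=1$ is Lemma \ref{lem:inside}. Otherwise the first block of $\omega$ has length $\ell\le k$. By Lemma \ref{lem:section} the sections of level $\ell$ are $(k-\ell)$-short, so by induction they represent elements of length at most $120^{j(k)-1}2^{k-\ell}$. Now apply Lemma \ref{lem:across}.
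\end{proof}

\begin{proof}[Proof of Theorem \ref{th:upper}]
Take $K$ trivial. By \eqref{eq:nocross} and Proposition \ref{prop:short}, for large $n$ we have $|X_n|\le\kappa(n)r_n$ with probability at least $1-Cn^{-4}$. By \eqref{eq:omega}, $\kappa(n)r_n=o(\eta(n)\sqrt{n\ln n})$. The Borel--Cantelli lemma gives \eqref{eq:upper}. The bound on $L(n)$ follows because $|X_n|\le Rn$ always.
\end{proof}

\section{Sharpness}\label{sec:sharp}
In this section $\mu$ is uniform on $\{a,b,c,d\}$. Fix $k\ge1$ with $\omega_{k-1}\ne\omega_k$, and let $m=2^k$. There are infinitely many such $k$. We show that points in different classes modulo $m$ separate at the diffusive rate, and deduce that one of them moves unusually far.

Define $h(x):=3x-1$ for $x>0$ and $h(x):=-3x$ for $x\le0$. For $x\ne0$,
\[
h(1-x)-h(x)=-2\sgn x,\qquad h(-x)-h(x)=\sgn x,
\]
and exactly two of $b,c,d$ send $x$ to $-x$. So $h(X_tx)$ is a martingale until the point reaches $0$. All starting points below are taken so large, in terms of $m$ and the time horizon, that their trajectories stay outside $[-4m,4m]$.

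\subsection{Separation of two points}

\begin{lemma}\label{lem:pair}
There are absolute constants $C_3\ge1$ and $\delta_1>0$ such that, if $x\not\equiv y\pmod m$ and $n\ge C_3m^2$, then
\[
\E\,|h(X_nx)-h(X_ny)|\ge\delta_1\sqrt n.
\]
\end{lemma}

\begin{proof}
The pair $(X_tx,X_ty)$ is a Markov chain with a symmetric kernel, and its coordinates remain incongruent modulo $m$. Call a state $z=(x,y)$ a \emph{junction} if $\omega_{\nu(x)}\ne\omega_{\nu(y)}$, and write $z-q:=(x-q,y-q)$.

Among any $2m$ consecutive translates $z-q$ there is a junction. Indeed, let $i:=\nu(x-y)\le k-1$. Some $k'\in\{k-1,k\}$ has $\omega_{k'}\ne\omega_i$, and then $k'>i$. If we choose $q$ with $\nu(x-q)=k'$, then $\nu(y-q)=i$.

From a state $z$ which is not a junction, the chain moves to $-(z-1)$ with probability $1/4$, moves to $-z$ with probability $1/2$, and otherwise stays. From a junction $z=(x,y)$, the letters $b,c,d$ lead to the three other junctions $(\pm x,\pm y)$, and the letter $a$ leads into the path
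\begin{equation}\label{eq:wire}
z,\quad-(z-1),\quad z-1,\quad-(z-2),\quad\dots,\quad-(z-J).
\end{equation}
Here $J=J(z)\le2m$ is the least $q\ge1$ such that $z-q$ is a junction. Every other state is an interior point of such a path. Hence the mean time to reach a junction from any state is at most $Cm^2$.

Starting from a junction $z$, the mean time until the next visit to a junction is exactly $J(z)$. To see this, note that by symmetry of the kernel the mean number of visits to an interior point $z'$ of \eqref{eq:wire} equals the probability that the chain from $z'$ leaves the path at $z$. The path is symmetric under reversal, so these probabilities sum to $J-1$ over the $2J-2$ interior points.

For a junction $z$, let $z^*$ be obtained by negating the coordinate of larger valuation. We claim that
\begin{equation}\label{eq:mirror}
J(z)\le2J(z^*).
\end{equation}
Suppose $p:=\nu(x)>\nu(y)$. For $1\le q<2^p$ we have $\nu(x-q)=\nu(-x-q)$, so $J(z)=J(z^*)$ if $J(z^*)<2^p$. In the remaining case, translation by $2^{p+1}$ preserves both valuations, and so $J(z)\le2^{p+1}\le2J(z^*)$.

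Let $T^+$ and $T^-$ be the mean numbers of times $t<n$ at which the coordinates have equal and opposite signs, respectively. Let $G_n(z)$ be the mean number of visits to $z$ at times $t<n$. Let $U_n^\pm$ be the sum of $G_n(z)J(z)$ over the junctions with equal or opposite signs. The relative sign is constant along \eqref{eq:wire}. Cutting the trajectory at its visits to junctions, we get $|U_n^\pm-T^\pm|\le Cm^2$, the error coming from the first and last pieces.

The map $z\mapsto z^*$ is an involution which reverses the relative sign, and $G_{n+1}(z^*)\ge G_n(z)/4$. With \eqref{eq:mirror} this gives
\[
U_n^+\le8U_{n+1}^-\le8U_n^-+16m.
\]
Therefore $n=T^++T^-\le9T^-+Cm^2$, and $T^-\ge n/10$ if $C_3$ is large.

Consider the martingale $M_t:=h(X_tx)-h(X_ty)$. When the signs are opposite, the letter $a$ changes it by $\pm4$. Hence $\E(M_n-M_0)^2\ge4T^-\ge2n/5$. Its increments are bounded by $4$, so $\E(M_n-M_0)^4\le Cn^2$. H\"older's inequality gives $\E|M_n-M_0|\ge\delta\sqrt n$. Since $|M_0|\le\E|M_n|$, we conclude that $\E|M_n|\ge\delta\sqrt n/2$.
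\end{proof}

\subsection{Selection of a fast point}

\begin{proof}[Proof of Theorem \ref{th:sharp}]
Put $T:=\lceil C_3m^2\rceil$ and $n:=kT$. Let $I_0$ consist of $m$ consecutive large integers. For $1\le i\le k$ let $I_i$ be the half of $I_{i-1}$ on which $h(X_{iT}x)$ is largest, with ties broken by a fixed rule. Let $\bar h_i$ be the average of $h(X_{iT}x)$ over $I_i$.

For a list of real numbers of even length, the average of the upper half exceeds the overall average by the mean distance to a median. By the triangle inequality this is at least half of the mean distance between two different entries. We apply this at time $iT$ and condition on the walk up to time $(i-1)T$. The martingale property and Lemma \ref{lem:pair} give
\[
\E\bar h_i\ge\E\bar h_{i-1}+\tfrac12\delta_1\sqrt T .
\]
Each generator changes $h$ by at most $2$, so $\bar h_k\le\bar h_0+3m+2|X_n|$. As $m\le\sqrt T$, we obtain
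\[
2L(n)\ge\left(\tfrac12\delta_1k-3\right)\sqrt T .
\]
Here $k\sqrt T=\sqrt{nk}$ and $\ln n\le Ck$. Letting $k\to\infty$ proves \eqref{eq:sharp}.
\end{proof}

\section{Realization}\label{sec:real}
We attach finite expanding lamp groups to some levels of the tree. Decorations of Grigorchuk groups by finite groups were used by Kassabov and Pak \cite{KP} to control volume growth. From Brieussel and Zheng \cite{BZ} we take the placement of two finite lamp subgroups far apart, the isolation of one factor by commutators, and the approximation of $f$ by piecewise linear functions. In their construction the lamps are visited by the shift of $\Z$. A torsion group has no such element, and Proposition \ref{prop:short} replaces it.

\subsection{Choice of scales and lamp groups}
The monotonicity assumptions make $f$ continuous. Take $t_1$ large, and let $t_{s+1}$ be the least $t$ satisfying
\begin{equation}\label{eq:scales}
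f(t)\ge8f(t_s)\qquad\text{and}\qquad\frac t{f(t)}\ge8\,\frac{t_s}{f(t_s)}.
\end{equation}
At $t=t_{s+1}$ one of these is an equality. Let $m_s=2^{k_s}$ be the least power of two with $m_s\ge t_s/f(t_s)$, and put
\[
l_s:=\frac{f(t_s)^2}{t_s},\qquad f_s(n):=\min\left\{m_sl_s,\ \frac n{m_s}\right\}.
\]
Then $m_{s+1}\ge4m_s$. By the choice of $t_1$ we may assume $m_s\ge2$ and $l_s\ge2$ for all $s$.

\begin{lemma}\label{lem:approx}
For $n\ge t_1$ we have $\max_sf_s(n)\ge f(n)/16$ and $\sum_sf_s(n)\le Cf(n)$.
\end{lemma}

\begin{proof}
Each $f_s(n)$ is within a factor $2$ of $f(t_s)\min\{1,n/t_s\}$. Let $t_s\le n\le t_{s+1}$. By \eqref{eq:scales} the sum is at most $C(f(t_s)+nf(t_{s+1})/t_{s+1})\le Cf(n)$. If the first relation in \eqref{eq:scales} is an equality, then $f(n)\le8f(t_s)\le16f_s(n)$. If the second is, then $f(n)\le nf(t_s)/t_s=8nf(t_{s+1})/t_{s+1}\le16f_{s+1}(n)$.
\end{proof}

Write $\mathrm{PSL}_2(\Z)=A*B$, where $A=\langle\alpha\rangle$ has order $2$ and $B=\langle\beta\rangle$ has order $3$. Choose primes $p_s$ with $l_s\le\ln p_s\le l_s+1$, and let $\Gamma_s:=\mathrm{PSL}_2(\mathbb F_{p_s})$. By Selberg's theorem these groups are expanders \cite[Section 4.4]{Lub}. That is, every real function $u$ on $\Gamma_s$, with mean $\bar u$, satisfies
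\begin{equation}\label{eq:selberg}
\|u-\bar u\|_2^2\le C\left(\|u(\alpha\,\cdot)-u\|_2^2+\|u(\beta\,\cdot)-u\|_2^2\right)
\end{equation}
with an absolute constant. In particular $\Gamma_s$ has diameter at most $Cl_s$ with respect to $A\cup B$. We write $[g,g']=gg'g^{-1}g'^{-1}$ and call the four elements $[\alpha,\beta^{\pm1}]^{\pm1}$ \emph{basic commutators}.

\begin{lemma}\label{lem:comm}
A word of length $q$ in $A\cup B$ with trivial image in $A\times B$ is a product of at most $2q$ basic commutators. Every element of $\Gamma_s$ is a product of at most $Cl_s$ basic commutators.
\end{lemma}

\begin{proof}
We have $\beta^i\alpha\cdot\beta^{i'}=[\beta^i,\alpha]\,[\alpha,\beta^{i+i'}]\cdot\beta^{i+i'}\alpha$. By induction, any word of length $q$ is a product of at most $2q$ basic commutators followed by one of the six elements $\beta^i$, $\beta^i\alpha$. This proves the first assertion.

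It also shows that the set $U\subset\Gamma_s$ of products of at most $Cl_s$ basic commutators has $|U|\ge|\Gamma_s|/6$. This set is symmetric, and it generates $\Gamma_s$ because $\Gamma_s$ is perfect. A geodesic of length $18$ with respect to $U$ would give seven disjoint translates of $U$. Hence $U^{17}=\Gamma_s$.
\end{proof}

\subsection{The group, its torsion and its growth}
Take $K=A\times B$ and $Y_s:=(\Z/2m_s\Z)\times\Gamma_s$. Let $a$ act on $Y_s$ through the first coordinate, and let $e=(v,\alpha',\beta')\in E$ act by
\[
e(0,\gamma)=(0,\alpha'\gamma),\qquad e(m_s,\gamma)=(m_s,\beta'\gamma),\qquad e(x,\gamma)=(v(x),\gamma)\quad(x\ne0,m_s).
\]
Define $\Delta$ to be the group generated by $S$ acting on the disjoint union of $\Z\times K$ and all the $Y_s$. It maps onto $W_\omega$. On each of these sets an element $g$ acts as $(x,\gamma)\mapsto(gx,\gamma_x\gamma)$, and we call $\gamma_x$ the \emph{lamp} of $g$ at $x$.

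For a word $w$, its lamp at $x\in\Z/2m_s\Z$ is given by a word of length at most $N_{k_s}(w)+1$ in $A\cup B$. We can compute its image in $A\times B$. Let $(\phi(x'),\psi(x'))$ be the lamp of $w$ at $x'\in\Z$ in $W_\omega$. Then the image is
\begin{equation}\label{eq:abel}
\Bigl(\prod_{x'\equiv x}\phi(x'),\ \prod_{x'\equiv x+m_s}\psi(x')\Bigr),
\end{equation}
with congruences modulo $2m_s$. Indeed, the residue $x$ is at $0$ precisely when one of the integers $x'\equiv x$ is at $0$. It is at $m_s$ precisely when the residue $x+m_s$ is at $0$.

\begin{lemma}\label{lem:group}
$\Delta$ is a torsion group of intermediate growth.
\end{lemma}

\begin{proof}
The group $W_\omega$ is torsion, since $G_\omega$ is torsion and $K$ is finite. So any $g\in\Delta$ has a power represented by a word $w$ that is trivial in $W_\omega$. For large $s$ we have $N_{k_s}(w)=0$, and then $w$ is trivial on $Y_s$ by \eqref{eq:abel}. The finitely many remaining sets $Y_s$ are finite. Hence $g$ has finite order.

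The growth is superpolynomial because $G_\omega$ is a quotient. For subexponential growth we repeat the contraction argument of \cite{G84}. Let $\Delta_k$ be defined like $\Delta$ from the sequence $\omega_k\omega_{k+1}\cdots$, keeping only the indices $s$ with $k_s\ge k$ and replacing $m_s$ by $2^{-k}m_s$. The relations \eqref{eq:rec} continue to hold. Thus an element of $\Delta_k$ is determined, up to boundedly many choices, by its sections of level $\ell$ in $\Delta_{k+\ell}$. Measure elements by the least number of letters of $E$ needed to write them. Let $\lambda_k\le\ln|E|$ be the resulting exponential growth rate of $\Delta_k$.

Choose $\ell$ so that $\omega_k,\dots,\omega_{k+\ell-1}$ include all three symbols. Take a word with $n$ letters of $E$ and pass to sections $\ell$ times. At each level cancel the subwords $aa$ and merge adjacent letters of $E$. If there are $M$ mergers in all, then the final sections contain $n-M$ letters of $E$.

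At one of these levels, at least $n/3$ of the original letters lie in the kernel of the current symbol. At most $2M$ of them ever take part in a merger, and at most $2^{\ell+1}$ are the first or last letter of $E$ in their word. Each remaining letter $e$ occurs in a subword $e'aeae''$, and by \eqref{eq:rec} it causes $e'$ and $e''$ to merge in one section. Hence $M\ge n/3-2M-2^{\ell+1}$, so that $n-M\le8n/9+2^\ell$. Counting the possible tuples of sections gives $\lambda_k\le\frac89\lambda_{k+\ell}$. By iteration, $\lambda_0=0$.
\end{proof}

\subsection{Writing the lamps of one level}

\begin{lemma}\label{lem:write}
Assign to each $x\in\Z/2m_s\Z$ a product of at most $q$ basic commutators. Some element of $\Delta$ has these lamps on $Y_s$, acts trivially outside $Y_s$, and has length at most $C\kappa(k_s+2)\,m_sq$.
\end{lemma}

\begin{proof}
Let $m=m_s$ and identify $\Z/2m\Z$ with the integers in $(-m,m]$. For each such $x$ take a word $h_x$ in $\{a\}\cup V$, with at most $m$ letters $a$, such that $h_x(0)=x$. For an $A$-valued function $\phi$ on $(-m,m]$, the word $\prod_xh_x\phi(x)h_x^{-1}$ acts trivially on $\Z$ and has lamps $\phi$. Each of its subwords acts on $\Z$ like a word with at most $2m$ letters $a$. Hence $N_{k_s+2}$ vanishes on it.

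Apply Proposition \ref{prop:short} with $K=A$. We obtain a word $u_\phi$ in $\{a\}\cup(V\times A)$, of length at most $4\kappa(k_s+2)m$, which has the same action on $\Z\times A$. In the same way we obtain $u_\psi$ for a $B$-valued function $\psi$. Each of these words involves only one of $A$ and $B$, so its lamps on every $Y_{s'}$ are given exactly by \eqref{eq:abel}.

Let $I\subset\Z/2m\Z$ be disjoint from $I+m$. Let $\phi$ equal $\alpha$ on $I\cup(I+m)$, let $\psi$ equal $\beta^{\pm1}$ on $I+m$, and let both be trivial elsewhere. On $Y_s$ the commutator $[u_\phi,u_\psi]$ has the lamp $[\alpha,\beta^{\pm1}]$ on $I$ and trivial lamps elsewhere. It acts trivially on the other sets, for the following reasons.
\begin{description}
\item[Case 1] On $\Z\times K$ the lamp group is abelian.
\item[Case 2] If $s'<s$, then $2m_{s'}$ divides $m$. The values of $\phi$ cancel in pairs in \eqref{eq:abel}, so $u_\phi$ is trivial on $Y_{s'}$.
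\item[Case 3] If $s'>s$, the non-trivial lamps of $u_\phi$ on $Y_{s'}$ lie within distance $m$ of $0$, and those of $u_\psi$ lie within distance $m$ of $m_{s'}\ge4m$. The supports are disjoint.
\end{description}
Using the two halves of $(-m,m]$ and the four basic commutators, we settle the case $q=1$ with eight such commutators or their inverses. The general case follows by taking products.
\end{proof}

\subsection{Bounding the displacement from above}
Let $n$ be large and assume \eqref{eq:cross}. Write $r=r_n$ and $\kappa=\kappa(n)$. By \eqref{eq:omega} we have $2\kappa r\le n$. By \eqref{eq:nocross} and Proposition \ref{prop:short}, there is a word $\bar w$ of length at most $\kappa r$ such that $u:=\bar w^{-1}w_n$ is trivial in $W_\omega$. It remains to write the lamps of $u$.

First let $m_s>2\kappa r$, and follow the distance $\|x\|$ to $2m_s\Z$ along a trajectory. By \eqref{eq:nocross}, while $w_n$ is read it cannot take both an even and an odd multiple of $r$ as values. So it varies by less than $2r$. While $\bar w^{-1}$ is read it varies by at most $\kappa r$. Hence $N_{k_s}(u)=0$, and $u$ is trivial on $Y_s$ by \eqref{eq:abel}.

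Next let $m_s\le2\kappa r$. Then $k_s+2\le n$. A crossing takes at least $m_s$ letters, so $N_{k_s}(u)\le N_{k_s}(w_n)+\kappa r/m_s+1$. By \eqref{eq:cross},
\[
m_s\bigl(N_{k_s}(u)+1\bigr)\le C\left(\frac n{m_s}+\kappa r\right).
\]
Now \eqref{eq:abel} and Lemmas \ref{lem:comm} and \ref{lem:write} give
\[
|X_n|\le\kappa r+C\kappa\sum_{s:\,m_s\le2\kappa r}\min\left\{m_sl_s,\ \frac n{m_s}+\kappa r\right\}.
\]
A term with $m_s\le n/r$ is at most $2\kappa f_s(n)$. Every other term is at most $2\kappa r$, and the number of these is at most $1+\log_4(2\kappa r^2/n)\le C\kappa\ln\ln n$. By Lemma \ref{lem:approx} and \eqref{eq:f}, we conclude that
\begin{equation}\label{eq:final-upper}
|X_n|\le C\kappa(n)^3f(n)\qquad\text{with probability at least }1-Cn^{-4}.
\end{equation}

\subsection{Bounding the displacement from below}

\begin{lemma}\label{lem:heat}
There is $\delta_2>0$ such that, for all $s$ and $n\ge2$, the $n$-step transition probabilities of the chain $X_ty$ on $Y_s$ are at most
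\[
4\exp\left(-\delta_2\min\{l_s,\ n/m_s^2\}\right).
\]
\end{lemma}

\begin{proof}
Let $m=m_s$. For a real function $u$ on $Y_s$ put $u_x:=u(x,\cdot)$ and
\[
\mathcal D:=\sum_{g\in S}\|u\circ g-u\|_2^2\le C\sum_g\mu(g)\|u\circ g-u\|_2^2 .
\]
The inequality holds because each element of $S$ is a fixed product of elements of the support of $\mu$.

The residues form the path $0,1,-1,\dots,m$. Its edges are given by $a$ and $V$, which do not change the coordinate in $\Gamma_s$. By the Cauchy--Schwarz inequality, $\|u_x-u_0\|_2^2\le2m\mathcal D$ for all $x$. Moreover
\[
\|u_0(\alpha\,\cdot)-u_0\|_2^2\le\mathcal D,\qquad\|u_m(\beta\,\cdot)-u_m\|_2^2\le\mathcal D .
\]
Hence $\|u_0(\beta\,\cdot)-u_0\|_2^2\le Cm\mathcal D$, and \eqref{eq:selberg} gives $\|u_x-\bar u_0\|_2^2\le Cm\mathcal D$ for all $x$. Summing over $x$, we see that the spectral gap of the chain is at least $\delta/m^2$.

Let $\lambda_i$ be the eigenvalues, with orthonormal eigenfunctions $\varphi_i$, and let $n'\in\{n-1,n\}$ be odd. Every $n$-step transition probability is at most $\max_y\sum_i|\lambda_i|^{n'}\varphi_i(y)^2$. The sum $\sum_i\lambda_i^{n'}\varphi_i(y)^2$ is a probability, so the negative eigenvalues contribute no more than the positive ones. We obtain the bound $2/|Y_s|+2e^{-\delta n'/m^2}$, and $|Y_s|\ge p_s\ge e^{l_s}$.
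\end{proof}

\begin{proof}[Proof of Theorem \ref{th:real}]
By Lemma \ref{lem:group} it remains to prove \eqref{eq:real}. For large $n$, Lemma \ref{lem:approx} provides $s$ with $f_s(n)\ge f(n)/16$. Put
\[
q:=\frac{f_s(n)}{m_s}=\min\{l_s,\ n/m_s^2\}.
\]
Since $m_s\le n/f_s(n)\le n$, we have $q\ge f_s(n)^2/n$. By \eqref{eq:f}, $q/\ln n\to\infty$.

Let $\varepsilon:=\delta_2/4$. At most $4^{\varepsilon q}$ elements of $\Gamma_s$ have length at most $\varepsilon q$ with respect to $A\cup B$. By Lemma \ref{lem:heat}, the probability that some lamp of $X_n$ on $Y_s$ is such an element is at most
\[
(2m_s)^2\cdot4^{\varepsilon q}\cdot4e^{-\delta_2q}\le n^{-2}
\]
for large $n$. Outside this event the lengths of the $2m_s$ lamps add up to at least $2\varepsilon m_sq$. A letter of $S$ changes this sum by at most $2$. Hence
\begin{equation}\label{eq:final-lower}
|X_n|\ge\varepsilon f(n)/16\qquad\text{with probability at least }1-n^{-2}.
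\end{equation}

By \eqref{eq:omega} we have $\kappa(n)^3=o(\eta(n))$. So \eqref{eq:final-upper}, \eqref{eq:final-lower} and the Borel--Cantelli lemma give \eqref{eq:real}. Together with $|X_n|\le Rn$, the same two estimates give the bounds on $L(n)$.
\end{proof}

\end{document}
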